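\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\newcommand\ZZ{{\mathbb Z}}
\newcommand\QQ{{\mathbb Q}}
\newcommand\CC{{\mathbb C}}
\newcommand\FF{{\mathbb F}}
\newcommand\PR{{\mathbb P}}
\newcommand\Qpb{{\bar\QQ_p}}
\newcommand\bcA{{\mathscr A}}
\newcommand\bcE{{\mathscr E}}
\newcommand\bcG{{\mathscr G}}
\newcommand\bcH{{\mathscr H}}
\newcommand\bcK{{\mathscr K}}
\newcommand\bcO{{\mathscr O}}
\newcommand\bcT{{\mathscr T}}
\newcommand\bcY{{\mathscr Y}}
\newcommand\bD{{\mathbf D}}
\newcommand\Hom{{\rm Hom}}
\newcommand\Aut{{\rm Aut}}
\newcommand\Sol{{\rm Sol}}
\newcommand\id{{\rm id}}
\newcommand\trdeg{{\rm tr.deg}}
\newcommand\lra{\longrightarrow}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newenvironment{pf}{\par\noindent{\em Proof}.}{\hfill$\square$\par\medskip}

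\begin{document}

\title[Abel-Jacobi kernels and Lefschetz pencils]
{\bf Non-trivial elements in the Abel-Jacobi kernels along a Lefschetz pencil}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
\noindent A correspondence acting non-trivially on holomorphic $m$-forms, $m\geq 2$, is known to give a non-zero element of an Abel-Jacobi kernel at the generic point of an $m$-dimensional variety. We prove that this element survives at the generic points of all but finitely many members of any Lefschetz pencil on that variety. The finite set of exceptions depends on the pencil alone, and not on the correspondence or on its target.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a smooth projective variety over an algebraically closed subfield $k$ of $\CC$, and let $L$ be a finitely generated extension of $k$. All Chow groups will have rational coefficients. The Abel-Jacobi kernel $T^c(X_L)\subset CH^c(X_L)$ consists of the classes whose cohomological and Abel-Jacobi invariants vanish for every embedding of $L$ into $\CC$ over $k$. Since the work of Mumford \cite{Mumford} and Bloch \cite{Bloch}, the main source of such classes has been the evaluation of correspondences at generic points. Gorchinskiy and Guletski\u\i\ \cite[Theorem 12]{GG} gave this method the following form. Let $S$ be smooth projective of dimension $d$, and suppose that $\alpha\in CH^c(S\times X)$ acts non-trivially on $H^{i,d}(S_\CC)$ for some $i\leq d-2$. Let $\alpha'(x)$ be $\alpha$ corrected by the Albanese projector and normalized at a closed point $x$. Then the value of $\alpha'(x)$ at the generic point of $S$ is a non-zero element of $T^c(X_{k(S)})$. They also observe that $S$ can be replaced by a linear section of dimension $m=d-i$.

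The Bloch-Beilinson conjectures leave room for one more hyperplane section. At this last step the $m$-form disappears, and the outcome depends on the hyperplane. Following examples of Schoen \cite{Schoen} and Nori, Green, Griffiths and Paranjape \cite{GGP} used Hilbert's irreducibility theorem to find good members in a pencil of curves on any surface with $p_g>0$ over a number field. M.~Saito \cite{Saito} obtained analogues in higher dimension, some of them conditional. Kahn \cite{Kahn} proved non-vanishing modulo algebraic equivalence. For surfaces of motivated abelian type he showed that the bad parameters are countable, and that finitely many of them lie in a given finitely generated field. Huybrechts \cite[Proposition 5.1]{Huybrechts} proved that a linear system on a $K3$ surface contains finitely many constant cycle curves of each given order. Over an algebraically closed field, all these results allow infinitely many bad members, even for a single correspondence.

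We show that a Lefschetz pencil has only finitely many bad members, in any dimension and for all correspondences at once. Our main result (Theorem \ref{maintheorem}) is the following.

\medskip
\begin{itemize}
\item[]{\it Let $\{D_t\}$ be a Lefschetz pencil on a smooth $m$-dimensional linear section of $S$. There is a finite subset of $\PR^1(k)$ such that, for every $t$ outside it, every $X$, and every $\alpha$ acting non-trivially on $H^{i,d}(S_\CC)$, the value of $\alpha'(x)$ at the generic point of $D_t$ is a non-zero element of $T^c(X_{k(D_t)})$. This element has transcendence degree exactly $m-1$ over $k$, and it remains non-zero modulo algebraically trivial cycles on $D_t\times X$.}
\end{itemize}
\medskip

For one correspondence this is a statement of relative Manin-Mumford type, in the spirit of \cite{MZ}. Here, however, the intermediate Jacobians are not algebraic, and one has to work modulo cycles supported over unknown divisors of $D_t$. The uniformity in $\alpha$ is of Zilber-Pink type, because it excludes infinitely many linear relations simultaneously.

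The proof is $p$-adic. We treat ramified and nearly unramified parameters separately, as in the work of Raynaud \cite{Raynaud}, Coleman \cite{Coleman} and Buium \cite{Buium} on torsion points and its extension by Dogra and Pandit \cite{DP}. Frobenius bounds the growth of horizontal sections from above, while $p$-curvature bounds it from below. Comparing the two bounds shows that a bad parameter near the boundary of a residue disc has many close conjugates. Any other parameter has conjugates close to its images under a lift of Frobenius. In both cases, infinitely many such tuples would contradict the Ax-Schanuel theorem of \cite{BCFN}, which was applied to $p$-adic unlikely intersections by Dogra \cite{Dogra}. This leads to a bound for the degrees of the bad parameters. We conclude by the theorem of Cadoret and Tamagawa \cite{CT}, which Kahn had already used for pencils on surfaces.

Section \ref{pencil} contains what we need on monodromy and functional transcendence. In Section \ref{discs} we choose the prime and estimate horizontal sections on residue discs. Section \ref{degenerate} turns the vanishing of a cycle class into a condition on such sections. The main theorem is proved in Section \ref{mainresult}, and Section \ref{examples} gives applications to zero-cycles and Griffiths groups.

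\section{Cohomology relative to a pencil}
\label{pencil}

Let $Y$ be an irreducible smooth projective complex variety of dimension $m\geq 2$, such that $\Omega=H^0(Y,\Omega^m_Y)$ is non-zero. Let $\{D_t\}$ be a Lefschetz pencil of hyperplane sections of $Y$. For smooth $D_t$ there is an exact sequence
\begin{equation}\label{ext}
0\lra H\lra H^m(Y,D_t)\lra V\lra 0\; .
\end{equation}
Here $V$ is the primitive part of $H^m(Y)$, and $H=H^{m-1}(D_t)/H^{m-1}(Y)$. We identify $H$ with the vanishing cohomology, which carries a non-degenerate intersection form $\langle\ ,\ \rangle$. Put
$$
b=\dim V\; ,\qquad h=\dim H\; ,\qquad r=\dim F^{m-1}H=\dim H/F^1H\; .
$$
Let $G={\rm Sp}(H)$ if $m$ is even, and $G={\rm SO}(H)$ if $m$ is odd.

\begin{lemma}
\label{monodromy}
We have $r\geq m$ and $h\geq 2m$, and $F^{m-1}H$ is not flat. The identity component of the Zariski closure of the monodromy group of $H^m(Y,D_t)$ is
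$$
A=G\ltimes\Hom(V,H)\; .
$$
In particular, the Lie algebra $\mathfrak g$ of $G$ is simple of dimension greater than $3$, and $A$ is perfect.
\end{lemma}

\begin{pf}
Fix $0\neq\omega\in\Omega$, and let $l_t$ be the linear form defining a general $D_t$. As $l$ runs through all linear forms, the residues of $l\omega/l_t$ span a subspace of $F^{m-1}H$ of dimension at least $m$. Thus $r\geq m$ and $h\geq 2r\geq 2m$. The monodromy representation on $H$ is absolutely irreducible, so $F^{m-1}H$ is not flat. By the theorem of the fixed part, the monodromy group of $H$ is then infinite. By \cite[4.4.1]{Deligne}, the identity component of its closure is $G$.

The group $H_m(Y,D_t)$ is generated by the Lefschetz thimbles $\Delta_j$, and the local monodromies act on it by $\gamma\mapsto\gamma\pm\langle\partial\gamma,\partial\Delta_j\rangle\Delta_j$, see \cite{Lamotke}. The vanishing cycles $\partial\Delta_j$ are conjugate up to sign, hence non-zero. Therefore $H^m(Y,D_t)$ has no non-zero invariant vectors. It follows that the boundary map $V\to H^1(\pi_1,H)$ is injective, and it stays injective on subgroups of finite index. The kernel of $A\to G$ is a $G$-submodule of $\Hom(V,H)$, so it equals $\Hom(V/V_1,H)$ for a subspace $V_1$. On the preimage of $V_1$ the group $A$ acts through the reductive group $G$. Hence (\ref{ext}) splits over $V_1$, and $V_1=0$.
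\end{pf}

Choose a smooth connected finite cover $P\to\PR^1$ over which the closure of the monodromy group is $A$ and the pencil has a projective semistable model $f:\bcY\to P$ mapping to $Y$. Let $Z\subset P$ be a finite set containing the points over the singular members, and put $P^\circ=P\smallsetminus Z$. We write $D_s$ for the fibre at $s\in P^\circ$. Let $\bcE$ be the $m$-th cohomology sheaf of the mapping fibre of
$$
R\Gamma_{\rm dR}(Y)\otimes\bcO_P\lra Rf_*\Omega^\bullet_{\bcY/P}(\log)\; .
$$
By \cite{Steenbrink}, the de Rham realization of (\ref{ext}) extends to an exact sequence
$$
0\lra\bcH\lra\bcE\lra V\otimes\bcO_P\lra 0
$$
of vector bundles on $P$, with logarithmic connections whose residues are nilpotent. The fibres of $f$ have dimension $m-1$, so each $\omega\in\Omega$ defines a global section $\tilde\omega$ of $\bcE$. At $s\in P^\circ$ it is the unique lift of $\omega$ to $F^m\bcE_s$.

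Given a local coordinate $y$ on $P$, put $\dot\omega=\nabla_{d/dy}\tilde\omega$. This is a section of $F^{m-1}\bcH$, so it is orthogonal to $F^1\bcH$. For $\omega\neq 0$ it is non-zero by Lemma \ref{monodromy}. Let $\bcE_\omega=\bcH\oplus\bcO\tilde\omega$, and let $\bcA_\omega$ be the bundle of those endomorphisms of $\bcE_\omega$ which have image in $\bcH$ and are skew-adjoint on $\bcH$. Both bundles inherit connections. Define a linear form on $\bcA_\omega$ by
$$
\Lambda_\omega(\gamma)=\langle\gamma(\tilde\omega),\dot\omega\rangle\; .
$$

\begin{lemma}
\label{cyclic}
If $\omega\neq 0$, then $\Lambda_\omega$ and its derivatives span $\bcA_\omega^\vee$ at the generic point of $P$. Consequently, $\Lambda_\omega$ kills no non-zero local horizontal section of $\bcA_\omega$.
\end{lemma}

\begin{pf}
The common kernel of these forms is stable under the connection. By Lemma \ref{monodromy}, it corresponds to an ideal of $\mathfrak g\ltimes H$. Every non-zero ideal contains $H$, whereas $\Lambda_\omega$ restricts on $\bcH\subset\bcA_\omega$ to the non-zero form $\langle\ ,\dot\omega\rangle$.
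\end{pf}

Let $\bcG$ be the variation of Hodge structure of weight $0$ on $P^\circ$ formed by the skew-adjoint endomorphisms of $\bcH$.

\begin{lemma}
\label{invariant}
There is a non-constant rational function $u$ on $P$ with the following property. If $q_1,q_2:Q\to P^\circ$ are dominant morphisms from an irreducible smooth variety, and the local systems $q_1^*\bcG$ and $q_2^*\bcG$ are isomorphic, then $u\circ q_1=u\circ q_2$.
\end{lemma}

\begin{pf}
In a flat frame, $s\mapsto\det F^1\bcG_s$ is a multivalued curve in a projective space. It is non-constant, since $F^1\bcG$ is a non-zero proper subbundle and $\mathfrak g$ is simple. Let $\PR^{a-1}$ be its linear span. The group $G$ acts on this span with finite kernel.

The Laguerre-Forsyth invariants of the curve are rational $j$-differentials $w_j$ on $P$, $3\leq j\leq a$. They are preserved by projective equivalences of germs, and they all vanish only for a rational normal curve \cite[Chapter II]{Wilczynski}. As $\dim G>3$, some $w_j$ is non-zero. Take a local parameter $\zeta$ with $(d\zeta)^j=w_j$. It is unique up to translations and $j$-th roots of unity. A lift $\mathbf c(\zeta)$ of the curve with constant Wronskian satisfies an equation
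$$
\mathbf c^{(a)}+\kappa_2\mathbf c^{(a-2)}+\dots+\kappa_a\mathbf c=0\; .
$$
The functions $\kappa_l^j$ are rational on $P$ and are preserved by projective equivalences of germs. If all of them were constant, a subgroup of finite index in the monodromy group would act on $\PR^{a-1}$ through translations of $\zeta$, hence commutatively. This is impossible, and we let $u$ be a non-constant $\kappa_l^j$.

Now let $q_1$ and $q_2$ be as in the statement. By the theorem of the fixed part, the one-dimensional space $\Hom(q_1^*\bcG,q_2^*\bcG)$ is a Hodge structure of weight $0$, so it has type $(0,0)$. The isomorphism therefore respects Hodge filtrations. At a general point of $Q$ it gives a projective equivalence between the germs of our curve at the two image points, whence $u\circ q_1=u\circ q_2$.
\end{pf}

We add the poles of $u$ to $Z$, and we put
$$
n=b(h+1)\; .
$$
Consider points $s_0,\dots,s_n$ of $P^\circ$ with values in a field, together with isomorphisms $\Phi_j:\bcE_{s_j}\to\bcE_{s_0}$ preserving $\bcH$. We call them {\it linked} if, over that field, there exist a non-zero form $\omega$ and a complement $V^\sharp$ to $\bcH_{s_0}$ in $\bcE_{s_0}$ such that
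\begin{equation}\label{linked}
\tilde\omega(s_j)\in\Phi_j^{-1}(V^\sharp)+F^1\bcH_{s_j}\; ,\qquad j=0,\dots,n\; .
\end{equation}
By an {\it arc} we mean a $\CC[[\epsilon]]$-point, which we also regard as a $\CC((\epsilon))$-point.

\begin{proposition}
\label{arcs}
{\rm (i)} Let $0\neq\omega\in\Omega$. Along a non-constant arc in $P^\circ$, no horizontal section of $\bcE$ is congruent to $\tilde\omega$ modulo $F^1\bcH$.

{\rm (ii)} Non-constant arcs $s_0,\dots,s_n$ in $P^\circ$ with pairwise distinct $u(s_j)$ cannot be linked by horizontal isomorphisms $\Phi_j$.
\end{proposition}

\begin{pf}
We use the following case of \cite[Theorem A]{BCFN}. Take a flat principal connection over an irreducible smooth variety $Q$, whose Galois group is the whole structure group $A'$ and is connected and perfect. If a non-constant arc in a horizontal leaf has Zariski dense projection to $Q$, then its Zariski closure has dimension greater than $\dim A'$. To deduce this, note first that a perfect group is sparse in the sense of loc.\ cit., because the Lie algebra of a Zariski dense analytic subgroup contains the derived algebra. Then apply the theorem to an analytic branch, containing the arc, of the intersection of the leaf with the Zariski closure of the arc.

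Let $Q$ be a resolution of the Zariski closure of $(s_0,\dots,s_n)$ in $(P^\circ)^{n+1}$, with projections $q_j$. The arc lifts to $Q$. We claim that the Galois group of $\oplus_jq_j^*\bcE$, which is the closure of its monodromy group, equals $A^{n+1}$. It surjects onto each factor. If it did not surject onto $G^{n+1}$, then Goursat's lemma for simple Lie algebras would make two of the local systems $q_j^*\bcG$ isomorphic on a finite cover of $Q$, contrary to Lemma \ref{invariant}. Its unipotent radical is thus a $G^{n+1}$-submodule of $\Hom(V,H)^{n+1}$ surjecting onto each summand. The summands have no common constituents, and the claim follows.

Fix a rational splitting of $\bcE\to V\otimes\bcO_P$ extending $\omega\mapsto\tilde\omega$. In a horizontal frame along $s_j$ it is given by a matrix $v_j\in\Hom(V,H)\otimes\CC((\epsilon))$. Let $\bcK\subset\CC((\epsilon))$ be the field generated by the points $s_j$ and the horizontal frames of the bundles $s_j^*\bcH$. Its transcendence degree over $\CC$ is at most $(n+1)(\dim G+1)$. The theorem quoted above gives
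\begin{equation}\label{AS}
\trdeg_\bcK\,\bcK(v_0,\dots,v_n)\geq(n+1)bh-n\; .
\end{equation}
The same argument for one arc shows that the entries of $v_0$ are algebraically independent over the corresponding field $\bcK$. This proves (i).

In (ii), the $\Phi_j$ are constant matrices in horizontal frames. Adjoin to $\bcK$ the coordinates of $\omega$ and of $V^\sharp$, at most $b+bh=n$ elements in all. Over the resulting field, (\ref{linked}) imposes $r$ independent affine linear equations on each $v_j$. Hence the left side of (\ref{AS}) is at most $(n+1)(bh-r)+n$. We get $(n+1)r\leq 2n$, which contradicts $r\geq 2$.
\end{pf}

\section{Residue discs}
\label{discs}

Cover $P$ by finitely many affine charts $U$, each with an \'etale coordinate $y$, on which $\bcE$, $\bcH$ and $\bcH/F^1\bcH$ are free. Put $U^\circ=U\smallsetminus Z$. Spread out all the above data over a finitely generated subring $R\subset\CC$, with fraction field $k_0$. After localizing $R$ we may assume the following.

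\begin{itemize}
\item[(a)] $Y$ and $P$ are smooth over $R$, the set $Z$ is a disjoint union of sections, and $f$ is semistable. The Hodge and de Rham cohomology sheaves, and the kernels and cokernels used above, are locally free and commute with base change.
\item[(b)] On every geometric fibre of $P$ over $R$, both $du$ and the Kodaira-Spencer map of $\bcH$ are non-zero.
\item[(c)] On every geometric fibre, the first assertion of Lemma \ref{cyclic} holds for every non-zero $\omega$.
\end{itemize}

For (c), note that the Wronskian of $\Lambda_\omega$ is a polynomial in $\omega$. The non-zero $\omega$ for which it vanishes identically form a constructible set which misses the generic fibre over $R$.

Put $c_0=m(h+b)2^{h+b}$. By \cite{Cassels}, we can choose a prime
$$
p>2c_0(n+1)
$$
and an embedding $R\subset\ZZ_p$. Extend it to an isomorphism of fields $\CC\cong\Qpb$, by which we identify the two fields. Let $K$ be the maximal unramified extension of $\QQ_p$, and let $|p|=p^{-1}$. In each residue disc of $P$ choose a $K$-rational centre, taking the point of $Z$ if there is one. Choose also a chart containing the disc, and let $z$ be the translate of $y$ vanishing at the centre. Norms of sections are computed in the integral bases of the chart.

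\begin{lemma}
\label{curvature}
Let $\omega$ be a non-zero $m$-form on $Y_{\bar\FF_p}$, and let $\psi=(\nabla_{d/dy})^p$ be the $p$-curvature of $\bcE_\omega$. Then the function $\Lambda_\omega(\psi)$ is non-zero.
\end{lemma}

\begin{pf}
The $p$-curvature is a horizontal section of $\bcA_\omega$. By \cite[Theorem 3.2]{Katz}, the graded pieces of the $p$-curvature of a Gauss-Manin connection are, up to sign, Frobenius pull-backs of the Kodaira-Spencer maps. The complement to $\bcH$ in $H^{m-1}_{\rm dR}$ of the fibres is constant, so $\psi\neq 0$ by (b). Now apply (c).
\end{pf}

We need three standard facts from logarithmic crystalline cohomology.

\medskip

(F1) {\it Frobenius structure}, see \cite{HK} and \cite{Shiho}. A logarithmic lift $\varphi$ of Frobenius, on a chart or on a disc, gives a horizontal map $\Phi:\varphi^*\bcE\to\bcE$. This map is integral, preserves $\bcH$, becomes invertible after inverting $p$, and has slopes in $[0,m]$. By Dwork's trick, the parallel transport from $s$ to the point with coordinate $y(s)+\xi$ is analytic in $(s,\xi)$ for $|\xi|<1$, subject to $|\xi|<|z(s)|$ on the discs centred in $Z$. On every disc, $\bcE$ has a basis of horizontal sections whose coefficients are analytic, or polynomial in $\log z$ with analytic coefficients if the centre is in $Z$.

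We write $\Sol(\bcE)$ for the $K$-vector space of such sections defined over finite subextensions of $K$. It carries Frobenius and the nilpotent operator $N=\partial/\partial\log z$. We also regard $N$ as a horizontal analytic endomorphism of $\bcE$ over the disc.

\medskip

(F2) {\it Comparison}, see \cite{Tsuji} and \cite{Beilinson}. For $s\in P^\circ(\Qpb)$, let
$$
0\lra H_s\lra E_s\lra V_p\lra 0
$$
be the $p$-adic \'etale realization of (\ref{ext}). These representations are potentially semistable. Write $\bD$ for Fontaine's functor $D_{\rm pst}$ and $(-)_{\rm dR}$ for $\bD(-)\otimes_K\Qpb$. Then $\bD(E_s)=\Sol(\bcE)$, compatibly with the exact sequences, with Frobenius and, up to a non-zero scalar, with $N$. The isomorphism $(E_s)_{\rm dR}\cong\bcE_s$ is evaluation at $s$.

Indeed, the integral model of $D_s$ given by $f$ is proper and log smooth of Cartier type. The comparison theorem of \cite{Beilinson} is functorial on the level of complexes, so it applies to the pair $(Y,D_s)$. By base change, the crystalline cohomology of the pair is the pull-back of $\bcE$. The Hyodo-Kato isomorphism comes from the unique Frobenius-equivariant trivialization of this pull-back \cite[1.13--1.16]{Beilinson}, which is the one provided by $\Sol(\bcE)$. We shall evaluate only $N$-stable subspaces, so the branch of the logarithm plays no role.

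\medskip

(F3) {\it Weights}. Call a disc {\it pure} if $N=0$ on $\Sol(\bcH)$. On a pure disc, $\Sol(\bcH)$ has Frobenius weight $m-1$. This is \cite{KM} if the centre is not in $Z$, and \cite[Theorem 10.8]{Crew} otherwise. As $V$ has weight $m$, there is a unique Frobenius-equivariant splitting
$$
e:V_K\lra\Sol(\bcE)\; .
$$
Its image is the part of weight $m$. It is killed by $N$, because $N$ lowers weights by $2$.

\medskip

Let $w=\sum_jw_j(z-a)^j$ be a non-zero vector-valued analytic function on a closed disc $B=\{|z-a|\leq\rho\}$. Denote by $\mu(w,B)$ the largest $j$ for which $|w_j|\rho^j$ is maximal. This is the number of zeros in $B$ of a general linear combination of the components of $w$. Hence it bounds the number of zeros of $w$, and $\sum_l\mu(w,B_l)\leq\mu(w,B)$ for disjoint discs $B_l\subset B$. Write $\|w\|_\rho$ for the Gauss norm on $B_\rho=\{|z|\leq\rho\}$. For $\rho<\rho'$ we have
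\begin{equation}\label{jensen}
\|w\|_{\rho'}\geq(\rho'/\rho)^{\mu(w,B_\rho)}\|w\|_\rho\; .
\end{equation}

\begin{lemma}
\label{growth}
Let $w\neq 0$ be a horizontal section of an exterior power of $\bcE$ on a residue disc, defined over $K$ and free of logarithms. If $\rho=p^{-\lambda}$ with $\lambda>0$, then $\mu(w,B_\rho)\leq 2c_0/\lambda$.
\end{lemma}

\begin{pf}
Work over a finite unramified extension of $\QQ_p$ over which $w$ and the centre are defined, and consider the space of all horizontal sections without logarithms. The lift $\varphi(z)=z^p$ makes $\Phi$ a semilinear automorphism of this space. The residue of the connection is nilpotent, so the space embeds into the fibre at $z=0$. The bound on slopes then gives $|\det\Phi|\geq p^{-c_0}$.

Put $\rho'=\rho^{1/p}$. Since $\Phi$ is integral, $\|\Phi v\|_{\rho'}\leq\|v\|_\rho$ for all $v$. Two ultrametric norms on a finite-dimensional space over a local field have a common orthogonal basis. For such a basis $v_1,v_2,\dots$ we obtain
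$$
|\det\Phi|\prod_l\|v_l\|_{\rho'}\leq\prod_l\|\Phi v_l\|_{\rho'}\leq\prod_l\|v_l\|_\rho\; .
$$
Each ratio $\|v_l\|_{\rho'}/\|v_l\|_\rho$ is at least $1$, so each is at most $p^{c_0}$. Thus $\|w\|_{\rho'}\leq p^{c_0}\|w\|_\rho$, and (\ref{jensen}) gives $\lambda(1-1/p)\mu(w,B_\rho)\leq c_0$.
\end{pf}

\section{Degenerate correspondences}
\label{degenerate}

Let $X$ be any irreducible smooth projective complex variety, and let $\beta\in CH^c(Y\times X)$. We call $\beta$ {\it essential} if it acts non-trivially on $H^{0,m}(Y)$. Equivalently, the transposed map
$$
\beta^*:T=H^{m+2\dim X-2c}(X)(\dim X-c)\lra H^m(Y)
$$
is non-zero on $F^m$ in algebraic de Rham cohomology.

We call $\beta$ {\it degenerate} along a smooth member $D$ of the pencil if, for some dense open $D^\circ\subset D$, its restriction to $D^\circ\times X$ is a sum of classes of the following two kinds:
\begin{itemize}
\item restrictions of algebraically trivial classes on $D\times X$;
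\item classes $(\pi\times\id)_*(q\times\id)^*\gamma$, where $\pi:D'\to D^\circ$ is finite \'etale, $q:D'\to Q$ is a morphism to a smooth affine variety of dimension at most $m-2$, and $\gamma\in CH^c(Q\times X)$.
\end{itemize}

Let $\Sigma$ be the set of those $s\in P^\circ(\CC)$ for which some essential correspondence, with some target $X$, is degenerate along $D_s$. Nothing is assumed about the field of definition of $X$ or about its reduction at $p$. Every finitely generated subfield of $\CC=\Qpb$ lies in a finite extension of $\QQ_p$, so $\bD$ can be applied to its geometric Galois representations.

\begin{lemma}
\label{galois}
Let $s\in\Sigma$. There exist a finitely generated field $k_1\supset k_0(s)$ and subrepresentations $V'\subset V_p$ and $M\subset\Hom(V',E_s)$ of its absolute Galois group, such that:
\begin{itemize}
\item[(i)] $F^mV'_{\rm dR}\neq 0$;
\item[(ii)] the image of $M$ in $\Hom(V',V_p)$ is the line spanned by the inclusion;
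\item[(iii)] if $M_0=M\cap\Hom(V',H_s)$, then $(M_0)_{\rm dR}$ sends $F^mV'_{\rm dR}$ into $F^1\bcH_s$.
\end{itemize}
\end{lemma}

\begin{pf}
Let $\beta$ be essential and degenerate along $D=D_s$. We may take $D^\circ$ affine. Write the algebraically trivial summand as $\Gamma_{a_1}-\Gamma_{a_0}$, where $a_0,a_1$ are points of a connected smooth projective curve $C$ and $\Gamma\in CH^c(C\times D\times X)$. Let $k_1$ be a field of definition for all these data. Cohomology in this proof is geometric \'etale cohomology with coefficients in $\QQ_p$.

By \cite{Deligne68}, $T[-m]$ is a direct summand of a shift and twist of $R\Gamma(X)$ in the derived category of $p$-adic sheaves on ${\rm Spec}(k_1)$. Continuous cycle classes \cite{Jannsen} give a square
$$
\begin{array}{ccc}
T[-m]&\stackrel{[a_1]-[a_0]}{\lra}&T[-m]\otimes R\Gamma(C)^\vee\\[2pt]
{\scriptstyle\beta^*}\big\downarrow&&\big\downarrow{\scriptstyle\Gamma^*}\\[2pt]
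R\Gamma(Y)&\lra&\tau_{\geq m-1}R\Gamma(D^\circ)\; .
\end{array}
$$
It commutes, because the summands of the second kind act through complexes $R\Gamma(Q)$ concentrated in degrees at most $m-2$. Complete the square to a morphism of triangles and take $H^m$ of the fibres of the rows. We obtain a Galois-equivariant map
$$
\theta:T\otimes\Pi\lra H^m(Y,D^\circ)\; ,\qquad 0\to H_1(C)\to\Pi\to\QQ_p\to 0\; ,
$$
whose composition with the map to $H^m(Y)$ is induced by $\beta^*$. Since $\Gamma$ is a cycle on $C\times D\times X$, the map $\theta$ sends $T\otimes H_1(C)$ into the image of $H_s$.

Let $I$ and $J$ be the kernel and the cokernel of $E_s=H^m(Y,D)\to H^m(Y,D^\circ)$. Then $I\subset H_s$ is a quotient of $H^{m-1}(D,D^\circ)$, and $J$ embeds into $H^m(D,D^\circ)$. These two groups are dual, with a twist by $m-1$, to cohomology groups of $D\smallsetminus D^\circ$, which has dimension at most $m-2$. Hence
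$$
I_{\rm dR}\subset F^1\bcH_s\qquad\hbox{and}\qquad F^mJ_{\rm dR}=0\; .
$$
The map $\theta$ induces a map $T\to J$. Let $T'$ be its kernel, so that $T'_{\rm dR}$ contains $F^mT_{\rm dR}$. Then $\theta$ gives a map $\Pi\to\Hom(T',E_s/I)$. The representation $V'=\beta^*(T')$ lies in $V_p$ and satisfies (i).

Let $T''$ be the kernel of $T'\to V'$, and let $\Pi'$ be the kernel of the induced map $\Pi\to\Hom(T'',H_s/I)$. The target of this map is pure of weight $-1$, so $\Pi'$ still surjects onto $\QQ_p$. We thus have a map $\Pi'\to\Hom(V',E_s/I)$, and we let $M\subset\Hom(V',E_s)$ be the preimage of its image. Property (ii) is clear. The image of $M_0$ in $\Hom(V',H_s/I)$ is a subquotient of $H_1(C)$, so its de Rham realization lies in $F^{-1}$. Therefore $(M_0)_{\rm dR}$ sends $F^mV'_{\rm dR}$ into $F^{m-1}\bcH_s+I_{\rm dR}\subset F^1\bcH_s$.
\end{pf}

Let $\Sigma(V')$ be the set of those $s\in\Sigma$ for which the above construction yields $V'$ for some choice of the data. By transport of structure,
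\begin{equation}\label{transport}
g\,\Sigma(V')=\Sigma(gV')\qquad\hbox{for all }g\in\Aut(\CC/k_0)\; .
\end{equation}
Let $\kappa$ be the number of connected components of the Zariski closure of the image of ${\rm Gal}(\bar k_0/k_0)$ in ${\rm GL}(V_p)$. Each $V'$ is stable under an open subgroup, hence under the identity component. So $V'$ has at most $\kappa$ conjugates, and $g^\kappa V'=V'$ for all $g$.

Both $\bD(V')\subset V_K$ and the Hodge filtration on $V$ are defined over $K$. For each $V'$ with non-empty $\Sigma(V')$ we can therefore fix a form
$$
\omega=\omega(V')\in\Omega_K\cap\bD(V')
$$
which is integral and non-zero modulo $p$.

\begin{lemma}
\label{subspace}
Let $s\in\Sigma(V')$ and $\omega=\omega(V')$. On the disc containing $s$ there is an $N$-stable $K$-subspace $W\subset\Sol(\bcE_\omega)$ whose values at $s$ span a space $W_s$ with
\begin{equation}\label{W}
\tilde\omega(s)\in W_s\qquad\hbox{and}\qquad W_s\cap\bcH_s\subset F^1\bcH_s\; .
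\end{equation}
If the disc is pure, then $e(\omega)\in W$.
\end{lemma}

\begin{pf}
Using (F2), let $W$ be the image of $\bD(M)$ under evaluation at $\omega$. It is $N$-stable because $N\omega=0$. By strictness, the inclusion of $V'$ lifts to $F^0M_{\rm dR}$, and such a lift sends $\omega$ to $\tilde\omega(s)$. The intersection $W_s\cap\bcH_s$ equals $(M_0)_{\rm dR}(\omega)$, which lies in $F^1\bcH_s$. On a pure disc, the inclusion has a lift of weight $0$ in $\bD(M)$. This lift is the restriction of $e$, since $\bD(\Hom(V',H_s))$ has weight $-1$.
\end{pf}

\section{Main result}
\label{mainresult}

We first show that $\Sigma$ lies in finitely many closed discs of radius less than $1$. The next lemma will be used twice.

\begin{lemma}
\label{affinoid}
Let $\bcT$ be a smooth affinoid over $\QQ_p$, let $s_0,\dots,s_n:\bcT\to U^\circ$ be analytic maps, and let $\Phi_j:s_j^*\bcE\to s_0^*\bcE$ be horizontal isomorphisms preserving $\bcH$. There is no infinite sequence in $\bcT(\Qpb)$ such that, at each of its terms, the points $s_j$ are linked and the values $u(s_j)$ are pairwise distinct, and such that each $s_j$ takes any given value only finitely often.
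\end{lemma}

\begin{pf}
The pairs $(\omega,V^\sharp)$ are parametrized by an affine space. Thus (\ref{linked}) is a system of equations in a polynomial ring over $\bcO(\bcT)$, which is noetherian. A sequence as in the statement lifts to a sequence of solutions with $\omega\neq 0$. Passing to a subsequence, we may assume that their Zariski closure is the spectrum of a domain $B$.

Let $\mathfrak m\subset B$ be the maximal ideal of one of these solutions, and let $g_j$ be the minimal polynomial over $\QQ_p$ of the value of $y(s_j)$ at it. The element $g=\prod_jg_j(y(s_j))$ lies in $\mathfrak m$. It is non-zero, as it vanishes at only finitely many terms of the sequence. So $g$ is not a zero divisor in the completion of $B$ at $\mathfrak m$, and it stays non-zero in some one-dimensional integral quotient of the completion. Normalizing this quotient, we get a homomorphism $B\to\Qpb[[\epsilon]]$ under which all the $s_j$ become non-constant arcs. The $\Phi_j$ remain horizontal, the $u(s_j)$ remain distinct, and $\omega$ remains non-zero. This contradicts Proposition \ref{arcs}(ii).
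\end{pf}

\begin{proposition}
\label{ramified}
There is $\rho_0<1$ such that $|z(s)|\leq\rho_0$ for all $s\in\Sigma$.
\end{proposition}

\begin{pf}
Suppose that $s$ runs through a sequence in $\Sigma$ with $|z(s)|\to 1$. We may assume that the sequence lies in one chart $U$. For each $s$ take $\omega$ and $W$ as in Lemma \ref{subspace}, and let $w$ generate $\det W$. This is a horizontal section of an exterior power of $\bcE_\omega$. It is free of logarithms, because $N$ is nilpotent and preserves $W$.

We shall use the following observation. An integral function on $U^\circ$, defined over $K$ and with poles of bounded order on $P$, has absolute value at most $1+o(1)$ at $s$. If it is non-zero modulo $p$, then this absolute value is $1+o(1)$. Indeed, the zeros of its reduction have bounded order, so the first term with unit coefficient in its Laurent expansion dominates once $|z(s)|$ is close to $1$.

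Put $\rho=p^{-1/(2p)}$, and let $B(s)$ be the closed disc of radius $\rho$ around $s$. We claim that, far enough in the sequence,
\begin{equation}\label{mass}
\mu(w,B(s))\geq p\; .
\end{equation}
The differential equation gives $d^jw/dy^j=G_jw$. The matrices $G_j$ are integral on $U^\circ$ and depend polynomially on $\omega$. Moreover, $G_p\equiv-\Psi$ modulo $p$, where $\Psi$ is a lift, also polynomial in $\omega$, of the $p$-curvature of $\bcE_\omega$, acting on the exterior power as a derivation.

Let $\ell$ be the linear form on $\bcE_\omega$ which kills $\tilde\omega$ and equals $\langle\ ,\dot\omega\rangle$ on $\bcH$. By (\ref{W}), we have $\tilde\omega(s)\in W_s\subset\ker\ell$. So $w(s)=\tilde\omega(s)\wedge\nu$ with $\iota_\ell\nu=0$, where $\iota_\ell$ denotes contraction. Expanding $\Psi w$, we find that at the point $s$
$$
\tilde\omega\wedge\iota_\ell(\Psi w)=\ell(\Psi\tilde\omega)\,w\; .
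$$
The function $\ell(\Psi\tilde\omega)$ is non-zero modulo $p$ by Lemma \ref{curvature}. By the observation,
$$
|G_p(s)w(s)|\geq(1-o(1))|w(s)|\; ,\qquad
|G_j(s)w(s)|\leq(1+o(1))|w(s)|\quad(j<p)\; .
$$
The $j$-th Taylor coefficient of $w$ at $s$ is $G_j(s)w(s)/j!$, and $\rho^p/|p!|=p^{1/2}$. Hence on $B(s)$ the $p$-th term is larger than all the preceding ones. This proves (\ref{mass}).

Write $|z(s)|=p^{-\lambda}$, and let $\delta$ be the number of conjugates of $s$ over $K$. Then $\lambda\geq 1/\delta$. If $a$ of these conjugates lie in $B(s)$, then the conjugates of $B(s)$ are $\delta/a$ disjoint discs inside $\{|z|\leq p^{-\lambda}\}$. Since $w$ is defined over $K$, each of them satisfies (\ref{mass}). Lemma \ref{growth} gives
$$
p\,\delta/a\leq 2c_0/\lambda\leq 2c_0\delta\; ,
$$
so $a>n+1$ by the choice of $p$.

Choose distinct conjugates $s_0=s,s_1,\dots,s_n$ in $B(s)$. All of them satisfy (\ref{W}) with the same $W$ and $\omega$. They are therefore linked by parallel transport: one can take for $V^\sharp$ any complement containing $\tilde\omega(s)$. Next, $|du/dy(s)|=1+o(1)$ by (b), while the $j$-th Taylor coefficient of $u$ at $s$ is at most $|z(s)|^{-j-O(1)}$. So $u$ is eventually injective on $B(s)$, and the values $u(s_j)$ are distinct.

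Remove from the generic fibre of the completion of $U$ the open discs of radius $\rho^{1/2}$ around the points of $Z$. Let $\bcT$ be the product of the resulting affinoid with the polydisc $|\xi_1|,\dots,|\xi_n|\leq\rho$. Let $s_0$ be the projection to the first factor, and define $s_j$ in the same residue disc by $y(s_j)=y(s_0)+\xi_j$. By (F1), parallel transport is analytic on $\bcT$. Our tuples form a sequence in $\bcT$ with $|z(s_j)|\to 1$ for every $j$. This contradicts Lemma \ref{affinoid}.
\end{pf}

\begin{proposition}
\label{unramified}
The set $\Sigma$ meets only finitely many residue discs.
\end{proposition}

\begin{pf}
Otherwise, let $s$ run through a sequence in $\Sigma$ with distinct reductions, all lying in one $U^\circ$. We may assume that $\rho_0\geq 1/p$ and $\rho_0\in p^\QQ$. Let $\varphi$ be the lift of Frobenius to the completion of $U^\circ$ with $\varphi(y)=y^p$, and let $\sigma\in{\rm Gal}(\Qpb/\QQ_p)$ lift the arithmetic Frobenius. Put
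$$
s_j=\sigma^{\kappa j}(s)\; ,\qquad j=0,\dots,n\; .
$$
By Proposition \ref{ramified}, $y(s)$ is within $\rho_0$ of a Teichm\"uller representative. Hence $s_j$ lies in the residue disc of $\varphi^{\kappa j}(s)$, at distance at most $\rho_0$ from that point. The tuples thus form a sequence in the product $\bcT$ of the generic fibre of the completion of $U^\circ$ with the polydisc of radius $\rho_0$, whose coordinates are $\xi_j=y(s_j)-y(s_0)^{p^{\kappa j}}$. On $\bcT$ define $\Phi_j$ as the parallel transport from $s_j$ to $\varphi^{\kappa j}(s_0)$, followed by the iterated Frobenius structure.

If $s\in\Sigma(V')$, then every $s_j$ lies in $\Sigma(V')$, by (\ref{transport}) and the definition of $\kappa$. The discs of these points are pure, so Lemma \ref{subspace} gives
$$
\tilde\omega(s_j)-e(\omega)(s_j)\in F^1\bcH_{s_j}\; ,\qquad\omega=\omega(V')\; .
$$
The maps $\Phi_j$ preserve the parts of weight $m$ in the spaces of horizontal sections. So the tuple is linked, with $V^\sharp$ the image of $e$ at $s_0$. Finally, $u(s_j)$ is congruent to $u(s)^{p^{\kappa j}}$ modulo the maximal ideal. The reduction of $u$ is non-constant, so these values are pairwise distinct for all but finitely many $s$. This again contradicts Lemma \ref{affinoid}.
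\end{pf}

\begin{theorem}
\label{finiteness}
Let $Y$ be an irreducible smooth projective complex variety of dimension $m\geq 2$. A Lefschetz pencil of hyperplane sections of $Y$ has only finitely many smooth members along which some essential correspondence is degenerate.
\end{theorem}

\begin{pf}
If $\Omega=0$, there are no essential correspondences. Otherwise we must show that $\Sigma$ is finite.

Fix a residue disc, and for $\omega\in\Omega$ define an analytic section of $\bcH/F^1\bcH$ on it by
$$
g_\omega=\tilde\omega-e(\omega)\quad\hbox{if the disc is pure}\; ,\qquad
g_\omega=N\tilde\omega\quad\hbox{otherwise}\; .
$$
The linear map $\omega\mapsto g_\omega$ is injective. In the first case this is Proposition \ref{arcs}(i). In the second it follows from Lemma \ref{cyclic}, since $N$ is then a non-zero horizontal section of $\bcA_\omega$. The map is defined over a finite extension of $\QQ_p$, so it remains injective over the completion of $\Qpb$. Any two Gauss norms are therefore equivalent on its finite-dimensional image. By (\ref{jensen}), the number of zeros of $g_\omega$ in $B_{\rho_0}$ is bounded independently of $\omega\neq 0$.

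By Lemma \ref{subspace}, the points of $\Sigma(V')$ in the disc are zeros of $g_{\omega(V')}$. Together with Propositions \ref{ramified} and \ref{unramified}, this gives a constant $c_1$ such that $\Sigma(V')$ has at most $c_1$ elements for every $V'$. By (\ref{transport}), each $s\in\Sigma$ has at most $\kappa c_1$ conjugates under $\Aut(\CC/k_0)$. Thus $s$ is algebraic over $k_0$, of degree at most $\kappa c_1$.

We now apply \cite[Theorem 1.1]{CT}. It concerns a $p$-adic local system on a smooth curve over a finitely generated field of characteristic $0$, whose geometric monodromy group has a perfect Lie algebra. It states that, at all but finitely many closed points of bounded degree, the image of the Galois group is open in the image of the arithmetic fundamental group. The local system with fibres $E_s$ satisfies the hypothesis. Indeed, its geometric monodromy group is Zariski dense in the perfect group $A$, so it has the same Lie algebra as $A$.

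It remains to see that the image is not open when $s\in\Sigma$. If it were, the space $M$ of Lemma \ref{galois} would be stable under $A$, and in particular under $\Hom(V_p,H_s)$. By property (ii) of that lemma, this forces $M_0=\Hom(V',H_s)$. That is incompatible with (i) and (iii), since $F^1\bcH_s\neq\bcH_s$.
\end{pf}

Let now $k$ be an algebraically closed subfield of $\CC$, and let $S$ be an irreducible smooth projective variety of dimension $d$ over $k$. Let $\pi_{2d-1}$ be its Albanese projector, and let $\pi_{2d}$ be the projector given by a closed point. For $\alpha\in CH^c(S\times X)$ and $x\in S(k)$, the modification introduced in \cite{GG} is
$$
\alpha'=\alpha\circ([\Delta]-\pi_{2d-1}-\pi_{2d})\; ,\qquad
\alpha'(x)=\alpha'-[S]\times\alpha'_x\; .
$$

\begin{theorem}
\label{maintheorem}
Let $0\leq i\leq d-2$ and $m=d-i$. Let $Y$ be a smooth intersection of $S$ with $i$ hyperplanes, of dimension $m$. Let $\{D_t\}$ be a Lefschetz pencil of hyperplane sections of $Y$, and let $\eta_t$ be the generic point of a smooth member $D_t$. There is a finite set $\Sigma_0\subset\PR^1(k)$, containing the singular members and depending only on the pencil, with the following property.

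Let $X$ be any irreducible smooth projective variety over $k$, and let $\alpha\in CH^c(S\times X)$ be such that
$$
(\alpha_\CC)_*:H^{i,d}(S_\CC)\lra H^{i+c-d,c}(X_\CC)
$$
is non-zero. Then, for every $t\in\PR^1(k)\smallsetminus\Sigma_0$ and every $x\in S(k)$:
\begin{itemize}
\item[(i)] $\alpha'(x)_{\eta_t}$ is a non-zero element of $T^c(X_{k(D_t)})$;
\item[(ii)] over the algebraic closure of $k(D_t)$, this element is not a sum of classes defined over subfields of transcendence degree less than $m-1$ over $k$;
\item[(iii)] the restriction of $\alpha'(x)$ to $D_t\times X$ is not algebraically equivalent to a cycle supported over a proper closed subset of $D_t$.
\end{itemize}
\end{theorem}

\begin{pf}
Let $\Sigma_0$ consist of the singular members and of the $k$-rational members excluded by Theorem \ref{finiteness} for $Y_\CC$. By \cite[Theorem 12 and Lemma 6]{GG}, the value of $\alpha'(x)_\CC$ at every closed point of $S_\CC$ lies in $T^c(X_\CC)$. Each embedding of $k(D_t)$ into $\CC$ over $k$ defines such a point, so $\alpha'(x)_{\eta_t}$ lies in $T^c(X_{k(D_t)})$.

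The correspondences $\alpha'(x)$ and $\alpha$ act in the same way in degrees at most $2d-2$. By the Lefschetz hyperplane theorem, the Gysin map $H^{0,m}(Y_\CC)\to H^{i,d}(S_\CC)$ is surjective. Hence the restriction $\beta$ of $\alpha'(x)_\CC$ to $(Y\times X)_\CC$ is essential. So $\beta$ is not degenerate along $(D_t)_\CC$, and (iii) follows.

An equality contradicting (ii) would hold over a finite extension of $k(D_t)$. It would spread out to a finite \'etale cover $D'$ of a dense open $D^\circ\subset D_t$, each summand being pulled back from a smooth affine variety of dimension at most $m-2$. Pushing forward to $D^\circ$ and dividing by the degree would make $\beta$ degenerate. This proves (ii), which contains the non-vanishing in (i).
\end{pf}

\begin{remark}
{\rm Smooth exceptional members do occur. On a smooth quartic $x_0^4=g(x_1,x_2,x_3)$, the section $x_0=0$ is fixed by a non-symplectic automorphism, so it is a constant cycle curve \cite{Huybrechts}. A general pencil through it is a Lefschetz pencil. Also, a Lefschetz pencil cannot be replaced by an arbitrary fibration. On the square of an elliptic curve, the essential correspondence $(a_1,a_2)\mapsto([a_1]-[0])\times([a_2]-[0])$ vanishes on every fibre on which $a_1$ is torsion.}
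\end{remark}

\begin{remark}
{\rm The Bloch-Beilinson conjectures predict that $m-1$ cannot be lowered for $k=\bar\QQ$. For $m=2$ this is the expected vanishing of Abel-Jacobi kernels over $\bar\QQ$. One may also ask whether the bad hyperplane sections lie in a proper Zariski closed subset of the whole linear system. We do not prove this. The estimates in Proposition \ref{ramified} use that a function on a curve has isolated zeros modulo $p$, and the theorem of \cite{CT} is likewise a statement about curves.}
\end{remark}

\section{Some examples}
\label{examples}

Let $X$ carry a non-zero $m$-form, $m\geq 2$, and let $Y\subset X$ be a smooth linear section of dimension $m$. The graph of the embedding is an essential correspondence. Hence, for all but finitely many members $D_t$ of a Lefschetz pencil on $Y$, the generic point of $D_t$ is not rationally equivalent on $X$ to a linear combination of points of smaller transcendence degree over $k$. In particular, a Lefschetz pencil on a surface with $p_g>0$ contains only finitely many constant cycle curves, with no bound imposed on their orders.

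\medskip

Let $S$ be such a surface, and let $\beta$ be its transcendental projector \cite{KMP}. It is essential, and its restriction to $D_t\times S$ is homologically trivial. By Theorem \ref{finiteness}, this restriction has infinite order in the Griffiths group of $D_t\times S$ for all but finitely many $t\in\PR^1(\CC)$. Thus the finiteness in \cite[Theorem 3]{Kahn} holds over algebraically closed fields, and without the assumption of motivated abelian type.

\medskip

Finally, the independence of $\Sigma_0$ from $\alpha$ turns non-vanishing into linear independence. If the actions of $\alpha_1,\dots,\alpha_l$ on $H^{i,d}(S_\CC)$ are linearly independent over $\QQ$, then so are the classes $\alpha_j'(x)_{\eta_t}$ for every $t\notin\Sigma_0$. As an illustration, let $E$ be an elliptic curve, $S=E^d$ and $X=E^m$. The projections of $S$ give points $a_1,\dots,a_d\in E(k(D_t))$ and zero-cycles
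$$
([a_{j_1}]-[0])\times\dots\times([a_{j_m}]-[0])\in T^m(E^m_{k(D_t)})\; ,\qquad j_1<\dots<j_m\; .
$$
The underlying correspondences pull back the invariant $m$-form of $E^m$ to a basis of $H^0(S,\Omega^m_S)$. Every non-trivial linear combination of them is therefore essential on $Y$. By Theorem \ref{finiteness}, these $\binom{d}{m}$ cycles are linearly independent for all but finitely many members of the pencil.

\begin{small}
\begin{thebibliography}{99}

\bibitem{Beilinson} A. Beilinson. On the crystalline period map. Camb. J. Math. 1 (2013).

\bibitem{BCFN} D. Bl\'azquez-Sanz, G. Casale, J. Freitag, J. Nagloo. A differential approach to Ax-Schanuel, I. arXiv:2102.03384.

\bibitem{Bloch} S. Bloch. Lectures on algebraic cycles. Duke Univ. Math. Series IV, 1980.

\bibitem{Buium} A. Buium. Geometry of $p$-jets. Duke Math. J. 82 (1996).

\bibitem{CT} A. Cadoret, A. Tamagawa. A uniform open image theorem for $\ell$-adic representations, II. Duke Math. J. 162 (2013).

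\bibitem{Cassels} J. W. S. Cassels. An embedding theorem for fields. Bull. Austral. Math. Soc. 14 (1976).

\bibitem{Coleman} R. Coleman. Ramified torsion points on curves. Duke Math. J. 54 (1987).

\bibitem{Crew} R. Crew. Finiteness theorems for the cohomology of an overconvergent isocrystal on a curve. Ann. Sci. \'Ecole Norm. Sup. 31 (1998).

\bibitem{Deligne68} P. Deligne. Th\'eor\`eme de Lefschetz et crit\`eres de d\'eg\'en\'erescence de suites spectrales. Publ. Math. IH\'ES 35 (1968).

\bibitem{Deligne} P. Deligne. La conjecture de Weil, II. Publ. Math. IH\'ES 52 (1980).

\bibitem{Dogra} N. Dogra. $p$-adic integrals and linearly dependent points on families of curves I. arXiv:2206.04304.

\bibitem{DP} N. Dogra, S. Pandit. A Buium-Coleman bound for the Zilber-Pink conjecture for curves inside abelian varieties. arXiv:2608.24474.

\bibitem{GG} S. Gorchinskiy, V. Guletski\u\i. Non-trivial elements in the Abel-Jacobi kernels of higher-dimensional varieties. arXiv:1009.1431.

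\bibitem{GGP} M. Green, P. Griffiths, K. Paranjape. Cycles over fields of transcendence degree one. Michigan Math. J. 52 (2004).

\bibitem{Huybrechts} D. Huybrechts. Curves and cycles on $K3$ surfaces, with an appendix by C. Voisin. Algebr. Geom. 1 (2014).

\bibitem{HK} O. Hyodo, K. Kato. Semi-stable reduction and crystalline cohomology with logarithmic poles. Ast\'erisque 223 (1994).

\bibitem{Jannsen} U. Jannsen. Continuous \'etale cohomology. Math. Ann. 280 (1988).

\bibitem{Kahn} B. Kahn. Albanese kernels and Griffiths groups, with an appendix by Y. Andr\'e. Tunisian J. Math. 3 (2021).

\bibitem{KMP} B. Kahn, J. Murre, C. Pedrini. On the transcendental part of the motive of a surface. In: Algebraic cycles and motives, vol. 2, Cambridge, 2007.

\bibitem{Katz} N. Katz. Algebraic solutions of differential equations ($p$-curvature and the Hodge filtration). Invent. Math. 18 (1972).

\bibitem{KM} N. Katz, W. Messing. Some consequences of the Riemann hypothesis for varieties over finite fields. Invent. Math. 23 (1974).

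\bibitem{Lamotke} K. Lamotke. The topology of complex projective varieties after S. Lefschetz. Topology 20 (1981).

\bibitem{MZ} D. Masser, U. Zannier. Torsion anomalous points and families of elliptic curves. Amer. J. Math. 132 (2010).

\bibitem{Mumford} D. Mumford. Rational equivalence of $0$-cycles on surfaces. J. Math. Kyoto Univ. 9 (1969).

\bibitem{Raynaud} M. Raynaud. Courbes sur une vari\'et\'e ab\'elienne et points de torsion. Invent. Math. 71 (1983).

\bibitem{Saito} M. Saito. Filtrations on Chow groups and transcendence degree. arXiv:math/0212057.

\bibitem{Schoen} C. Schoen. Zero cycles modulo rational equivalence for some varieties over fields of transcendence degree one. Proc. Sympos. Pure Math. 46, Part 2 (1987).

\bibitem{Shiho} A. Shiho. Relative log convergent cohomology and relative rigid cohomology I. arXiv:0707.1742.

\bibitem{Steenbrink} J. Steenbrink. Limits of Hodge structures. Invent. Math. 31 (1976).

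\bibitem{Tsuji} T. Tsuji. $p$-adic \'etale cohomology and crystalline cohomology in the semi-stable reduction case. Invent. Math. 137 (1999).

\bibitem{Wilczynski} E. J. Wilczynski. Projective differential geometry of curves and ruled surfaces. Teubner, 1906.

\end{thebibliography}
\end{small}

\end{document}
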